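\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
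\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Rational surface singularities with only the Artin component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Koll\'ar's conjecture that a rational surface singularity has an irreducible deformation space if all its exceptional curves have self-intersection at most $-5$. De Jong and van Straten had proved this when the fundamental cycle is reduced. More generally, for rational singularities without $(-2)$-curves, we characterize irreducibility by two forbidden subgraphs. The proof gives a decomposition, resembling one in Fung's work on symplectic fillings of lens spaces, of the smoothings of every rational surface singularity.
\end{abstract}
\maketitle

\section{Introduction}

Smoothings of surface singularities connect deformation theory with the topology of 4-manifolds, since their Milnor fibres are Stein fillings of the link. The deformation space of a rational singularity always has a component whose Milnor fibre is diffeomorphic to the minimal resolution, called the \textit{Artin component} \cite{Art74}. A basic problem is to tell from the resolution graph whether there are others. It has been studied for cones over rational normal curves \cite{Pin74}, for quotient singularities \cite{KSB88}, for sandwiched singularities \cite{dJvS98}, and from the symplectic side \cite{Lis08,NPP10,PlS23,Fun26}.

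We write $(X,0)$ for a rational complex surface singularity, $\Def(X)$ for the reduced base of its semi-universal deformation, and $\tX\to X$ for its minimal resolution. The exceptional divisor $E=\sum_v E_v$ has $n$ components. Its dual graph $\Gamma$ has weight $E_v^2=-b_v\le -2$ at the vertex $v$. The \textit{Milnor number} $\mu$ of a smoothing $\cX\to\Delta$ is the second Betti number of its Milnor fibre.

A $(-4)$-curve always produces a second component of $\Def(X)$. Koll\'ar predicted that curves of lower self-intersection never do; see \cite{Kol91} and \cite[\S 6]{dJvS98}.

\begin{conj}[Koll\'ar]\label{conj}
If $b_v\ge 5$ for all $v$, then the Artin component is the only component of $\Def(X)$.
\end{conj}

De Jong and van Straten \cite[Thm.~6.21]{dJvS98} proved this when the fundamental cycle is reduced, that is, when each $b_v$ is at least the valency of $v$. Plamenevskaya and Starkston \cite[Thm.~1.2]{PlS23} proved a symplectic version under the same assumption. These proofs use a plane curve model or a planar open book, and a general rational singularity has neither.

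Koll\'ar also conjectured that the canonical algebra $\bigoplus_{k\ge0}\cO_{\cX}(kK_{\cX})$ of every smoothing of $X$ is finitely generated \cite[Conj.~6.2.1]{Kol91}, which would give a way to find all components. Park and Shin \cite{PS26b} recently disproved this. They also proved finite generation when $b_v$ exceeds the valency by at least $3$ at every vertex of valency at least $3$, a condition that again forces the fundamental cycle to be reduced. To our knowledge, Conjecture~\ref{conj} has remained open for non-reduced fundamental cycles. A simple graph of this kind is a $(-5)$-vertex joined to six other $(-5)$-vertices.

For linear graphs there is a complete answer. Let $\cF$ be the set of chains whose sequence of $b_v$'s is one of
\[
(4+k,2^{[k]}),\qquad (3,2^{[k]},3),\qquad (5+k,2^{[s]},3,2^{[k+2]}),\qquad (2+s,5+k,2^{[k]},3,2^{[s]}),
\]
with $k,s\ge0$. Fung \cite[Thm.~1.1 and Rem.~1.2]{Fun26} showed that the standard contact structure on a lens space has a symplectic filling with smaller second Betti number than the canonical plumbing exactly when the plumbing graph has an induced subgraph in $\cF$.

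We prove a criterion of this kind with no assumption on the shape of $\Gamma$ or on the fundamental cycle. The two graphs in it are the members of $\cF$ that have no $(-2)$-vertex.

\begin{thm}\label{thm:main}
Let $X$ be a rational surface singularity with $b_v\ge3$ for all $v$. Then these three conditions are equivalent:
\begin{enumerate}[label=(\roman*), font=\upshape]
\item\label{it:mu} every smoothing of $X$ has $\mu=n$;
\item\label{it:irr} the Artin component is the only component of $\Def(X)$;
\item\label{it:graph} $\Gamma$ contains neither $\overset{-4}{\bullet}$ nor $\overset{-3}{\bullet}\!\!\text{------}\!\!\overset{-3}{\bullet}$ as an induced subgraph.
\end{enumerate}
\end{thm}

Condition \ref{it:graph} holds when all $b_v\ge5$, so we obtain:

\begin{cor}\label{cor:kollar}
Conjecture~\ref{conj} is true.
\end{cor}

Theorem~\ref{thm:main} comes from a statement about all rational singularities. A \textit{partial resolution} of $X$ will mean a normal surface $Y$ obtained from $\tX$ by contracting some of the $E_v$. We allow $Y=\tX$ and $Y=X$. A smoothing \textit{lifts to $Y$} if there is a proper map $\cY\to\cX$, an isomorphism over $\cX\setminus0$, such that $\cY$ is flat over $\Delta$ and the map of central fibres is $Y\to X$. Each singular point $y\in Y$ then inherits a smoothing. We write $\mu_y$ for its Milnor number, $\Gamma_y\subset\Gamma$ for the graph of $y$, and $n_y$ for the number of vertices of $\Gamma_y$.

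\begin{thm}\label{thm:lift}
Every smoothing of a rational surface singularity lifts to a partial resolution $Y$ such that, at each singular point $y\in Y$,
\begin{equation}\label{eq:main}
\sum_{v\in\Gamma_y}(b_v-3)\le 1-\mu_y,
\end{equation}
and such that $\mu_y<n_y$ unless $y$ is a rational double point.
\end{thm}

\begin{rem}\label{rem:T}
For $m=1,2$, the family $\{xy=z^{2m}+t\}/\pm1$, where $-1$ changes the signs of $x,y,z$, smooths the singularity with graph $(4)$ or $(3,3)$ respectively. It has $n=m$ and $\mu=m-1$, so equality holds in \eqref{eq:main}.
\end{rem}

\subsection*{Applications}

Define the \textit{defect} $d(X)$ to be the maximum of $n-\mu$ over all smoothings of $X$. For a connected subgraph $D\subset\Gamma$, let $X_D$ be the singularity obtained by contracting the curves of $D$. We call $D$ \textit{light} if $\sum_{v\in D}(b_v-3)\le1$. A collection of connected subgraphs is \textit{separated} if no two of them share a vertex or are joined by an edge. The next result, proved in Section~\ref{sec:main}, reduces the computation of the minimum Milnor number to light graphs.

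\begin{cor}\label{cor:defect}
Let $X$ be any rational surface singularity. Then $\Def(X)$ is irreducible if and only if $d(X)=0$. Moreover,
\[
d(X)=\max\sum_i d(X_{D_i}),
\]
where $\{D_i\}$ runs over the (possibly empty) separated collections of light subgraphs of $\Gamma$.
\end{cor}

Theorem~\ref{thm:lift} also gives a new case of the finite generation conjecture, with no restriction on valencies.

\begin{cor}\label{cor:four}
Suppose that $b_v\ge4$ for all $v$. Then the canonical algebra of every smoothing of $X$ is finitely generated. The minimum Milnor number is $n-\alpha$, where $\alpha$ is the largest number of pairwise non-adjacent $(-4)$-vertices of $\Gamma$.
\end{cor}

\begin{proof}
The light subgraphs are the single $(-4)$-vertices. Each has defect $1$ by Remark~\ref{rem:T}, so Corollary~\ref{cor:defect} gives $d(X)=\alpha$.

Lift a smoothing as in Theorem~\ref{thm:lift}. Each singular point $y\in Y$ is a cone over the rational normal quartic, and $\mu_y=0$. Such a smoothing is a base change of the first family in Remark~\ref{rem:T} \cite{Pin74}, so $2K_{\cY}$ is Cartier. The pullback of $K_Y$ to $\tX$ is $K_{\tX}$ plus half the sum of the contracted curves. It therefore has degree at least $b_v-2>0$ on each remaining curve $E_v$. Thus $K_{\cY}$ is ample over $\cX$. Since $\cY\to\cX$ contracts no divisor, the canonical algebra of $\cX$ is the direct image of that of $\cY$, which is finitely generated.
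\end{proof}

Some $(-2)$-curves can be allowed if we use the whole of Fung's list.

\begin{cor}\label{cor:mixed}
Suppose that every light subgraph of $\Gamma$ containing a $(-2)$-vertex is a chain. Then $\Def(X)$ is irreducible if and only if $\Gamma$ has no induced subgraph in $\cF$.
\end{cor}

\begin{proof}
The Milnor fibres of a cyclic quotient singularity are, up to diffeomorphism, exactly the minimal symplectic fillings of its link \cite{NPP10}. By Fung's theorem, a chain $D$ therefore has $d(X_D)>0$ if and only if it contains a member of $\cF$. By Theorem~\ref{thm:main}, the same holds when $D$ has no $(-2)$-vertex. So it holds for every light $D\subset\Gamma$. All members of $\cF$ are light, and Corollary~\ref{cor:defect} finishes the proof.
\end{proof}

\begin{rem}
The hypothesis of Corollary~\ref{cor:mixed} cannot be dropped. A $(-6)$-vertex joined to four $(-2)$-vertices contains no member of $\cF$, but this log canonical singularity has a smoothing with $\mu=1$; see \cite{Pro19}.
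\end{rem}

Our arguments use the total space of a smoothing, so they do not apply to fillings that are not Milnor fibres.

\begin{ques}
Suppose that $X$ satisfies the conditions of Theorem~\ref{thm:main}. Is every minimal symplectic filling of its link diffeomorphic to the minimal resolution?
\end{ques}

\subsection*{Proof outline for Theorem~\ref{thm:lift}}

The argument has a parallel in \cite[\S3]{Fun26}. There a filling is encoded, following Lisca \cite{Lis08}, by a tuple built from \textit{end} and \textit{middle} blowups. The drop in the second Betti number is the number of middle blowups, and all end blowups can be performed first. This cuts the tuple into blocks, each grown from a single gap by middle blowups alone. The tuple has length $1+\sum(b_v-2)$. If it consists of one block, it follows that $n-\mu=\sum(b_v-2)-1$, which is equality in \eqref{eq:main}.

For a general graph there are no tuples, so we carry out the counting and the cutting with pluricanonical forms. The drop $n-\mu$ counts the bicanonical forms that extend to $\cX$ and have poles on $\tX$ (Lemma~\ref{lem:count}). We call $E_v$ \textit{polar} if some extendable pluricanonical form has a pole along it. A smoothing for which every curve is polar plays the role of a single block. In that case, by following pole orders through end and middle blowups of $\tX$, we show that every bicanonical form with simple poles extends. This gives \eqref{eq:main} (Lemma~\ref{lem:block}). Otherwise, unless $X$ is a rational double point, we can cut the smoothing along a non-polar curve (Lemma~\ref{lem:cut}) and use induction.

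The count is a form of the Riemann--Roch formulas of Wahl and Looijenga \cite{Wah81,Loo86}. The modules of extendable forms are also studied by Park and Shin \cite{PS26a,PS26b}; in \cite{PS26b} they obtain such a count in every degree, and prove their finite generation theorem by bounding pole orders. Our way of extending forms is the one used for invariance of plurigenera \cite{Siu98,Kaw99}.

\subsection*{Structure of the article}

Section~\ref{sec:background} collects known results. Section~\ref{sec:setup} introduces polar curves and proves the inequality for a single block. Section~\ref{sec:cut} shows how to cut a smoothing. Section~\ref{sec:main} deduces Theorem~\ref{thm:lift}, Corollary~\ref{cor:defect} and Theorem~\ref{thm:main}.

\subsection*{Notations}

The symbol $2^{[k]}$ stands for a string of $k$ twos, and $e$ is the topological Euler characteristic. We put $K=K_{\tX}$. For a divisor $G$ supported on $E$, we write $H^0(kK+G)$ for the module of $k$-canonical forms on $\tX$ with poles bounded by $G$, and regard its elements as forms on $X\setminus0$. A divisor on $\tX$ is \textit{nef} if it has non-negative degree on every $E_v$.

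\section{Rational singularities and their smoothings}\label{sec:background}

We begin with the basic properties of rational singularities.

\begin{lem}[\cite{Art66,Lip69,Lau72}]\label{lem:rational}
Let $X$ be a rational surface singularity.
\begin{enumerate}[font=\upshape]
\item $E$ is a tree of smooth rational curves with normal crossings. In particular, $K\cdot E_v=b_v-2$, $(K+E)\cdot E=-2$ and $\chi(\cO_E)=1$.
\item A nef divisor $L$ on $\tX$ is generated by global sections, and $H^1(\tX,L)=0$.
\item Every $X_D$ is rational.
\item Every holomorphic $2$-form on $X\setminus0$ extends to any resolution of $X$.
\end{enumerate}
\end{lem}

The link of $X$ is a rational homology sphere. Hence a Milnor fibre $M$ has vanishing first Betti number, and $e(M)=1+\mu$.

\begin{thm}[\cite{Art74}]\label{thm:artin}
There is an irreducible component of $\Def(X)$, the Artin component, such that an arc in $\Def(X)$ lies in it if and only if the induced family has a simultaneous resolution after a finite base change. Its general fibre is smooth, and its smoothings have $\mu=n$. For a rational double point it is all of $\Def(X)$.
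\end{thm}

Nearby fibres of a deformation of $X$ have rational singularities \cite{Elk78}, and these are smoothable. By openness of versality, the general fibre over every component of $\Def(X)$ is therefore smooth.

\begin{thm}[{\cite[Appendix]{Loo86}}]\label{thm:global}
Every smoothing of an isolated singularity is isomorphic to the germ, at a point $0$, of a flat projective morphism $\overline{\cX}\to T$ to a smooth algebraic curve which is smooth at all other points of the fibre through $0$.
\end{thm}

We use the following case of relative Kawamata--Viehweg vanishing.

\begin{thm}[{\cite[Thm.~1-2-3]{KMM87}}]\label{thm:KV}
Let $f$ be a projective birational morphism from a smooth variety $\cZ$. If $B$ is an $f$-nef $\mathbb{Q}$-divisor whose fractional part has simple normal crossing support, then $R^1f_*\cO(K_{\cZ}+\lceil B\rceil)=0$.
\end{thm}

The case $B=0$ is Grauert--Riemenschneider vanishing, which also holds for analytic spaces.

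Suppose that a smoothing lifts to $Y$. Its Milnor fibre is obtained from $Y$ by replacing a neighbourhood of each singular point with the local Milnor fibre. Using the local minimal resolutions instead gives $\tX$. Comparing Euler characteristics, we get
\begin{equation}\label{eq:additive}
n-\mu=\sum_y(n_y-\mu_y).
\end{equation}

The standard construction of smoothings from partial resolutions gives a lower bound for the defect. It is not needed for Theorem~\ref{thm:lift} or Corollary~\ref{cor:kollar}.

\begin{lem}\label{lem:monotone}
For every separated collection $\{D_i\}$, we have $d(X)\ge\sum_i d(X_{D_i})$.
\end{lem}

\begin{proof}
Let $Y$ be the contraction of the $D_i$, and choose a smoothing of each $X_{D_i}$ that realizes its defect. As $H^2(Y,T_Y)=0$, these smoothings are induced by a deformation of $Y$. As $H^1(Y,\cO_Y)=0$, that deformation blows down to a deformation of $X$; see \cite[\S1]{Wah76} and \cite[\S3]{KSB88}. Its general fibre $Y_t$ is a resolution of $X_t$, and $e(Y_t)=1+n-\sum d(X_{D_i})$. By openness of versality, we can smooth all singular points of $X_t$ along their Artin components. The result is a Milnor fibre of $X$. It has the Euler characteristic of the minimal resolution of $X_t$, which is at most $e(Y_t)$.
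\end{proof}

\section{Set up}\label{sec:setup}

Fix a smoothing of $X$ and a model $\overline{\cX}\to T$ as in Theorem~\ref{thm:global}. Let $t$ be a local parameter on $T$. Until Section~\ref{sec:contract} we work algebraically, so that $\cX$ is the spectrum of the local ring of $\overline{\cX}$ at $0$, and $X=\{t=0\}$. The scheme $\cX$ is normal, and $t$ is smooth on $\cX\setminus0$. For $k\ge0$, put
\[
\cR_k=H^0(\cX\setminus0,\omega_{\cX/T}^{\otimes k}),\qquad
R_k=\operatorname{im}\bigl(\cR_k\to H^0(X\setminus0,\omega_X^{\otimes k})\bigr).
\]
These are finitely generated modules, and $R_k=\cR_k/t\cR_k$. The elements of $R_k$ are the forms that extend to $\cX$.

\subsection{Two types of blowups}

Let $h\colon S\to\tX$ be a composition of blowups at points over $0$. At each stage the reduced preimage of $E$ has simple normal crossings. Adapting the terms of \cite{Fun26}, we call a blowup a \textit{middle blowup} if its centre lies on two components of that preimage, and an \textit{end blowup} if it lies on only one.

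A \textit{curve over $X$} is a component $F$ of $h^{-1}(E)$ for some $h$, identified with its strict transforms. For a divisor $G$ on $\tX$, let $\ord_F(G)$ be the coefficient of $F$ in $h^*G$. The log discrepancy $A(F)\ge1$ is defined by
\[
K_S-h^*K=\sum_F(A(F)-1)F.
\]

\begin{lem}\label{lem:blowups}
For every curve $F$ over $X$, we have $\ord_F(E)\le A(F)$. If $F\ne E_v$, then $\ord_F(E_v)<A(F)$.
\end{lem}

\begin{proof}
Let $G$ be $E$ or $E_v$, and put $\lambda(F)=A(F)-\ord_F(G)$. On $\tX$, the function $\lambda$ is $0$ on the components of $G$ and $1$ on the other components of $E$. An end blowup on $F'$ creates a curve with value $\lambda(F')+1$. A middle blowup at $F'\cap F''$ creates one with value $\lambda(F')+\lambda(F'')$. So $\lambda\ge0$, and a new zero arises only from a middle blowup between two zeros. When $G=E_v$ there is only one zero at the start, so no other ever appears.
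\end{proof}

\subsection{Extending pluricanonical forms}

\begin{defn}
For $N\ge1$ and a curve $F$ over $X$, let
\[
p_N(F)=\frac1N\max\{-\ord_F(\dv s)\mid 0\ne s\in R_N\},
\]
where $\dv s$ is the divisor of the form $s$ on $\tX$. The curve $E_v$ is \textit{polar} if $p_N(E_v)>0$ for some $N$.
\end{defn}

Taking powers of forms shows that $p_{N'}(F)\ge p_N(F)$ when $N$ divides $N'$. The next lemma says that poles in one degree force poles in other degrees.

\begin{lem}\label{lem:extend}
Let $k\ge0$ and $N\ge1$ be integers, and let $G$ be an integral divisor supported on $E$. If
\[
\ord_F(G)<A(F)+k\,p_N(F)
\]
for every curve $F$ over $X$, then $H^0((k+1)K+G)\subset R_{k+1}$.
\end{lem}

\begin{proof}
Choose a projective resolution $f\colon\cZ\to\cX$, an isomorphism over $\cX\setminus0$, such that $f^{-1}(X)$ is a divisor with simple normal crossing support and $\cR_N$ generates an invertible sheaf on $\cZ$. The strict transform $S$ of $X$ is smooth, so $S\to X$ factors through a composition of blowups $h\colon S\to\tX$.

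Put $P=K_{\cZ}+S$. Over $\cX\setminus0$, we identify $\omega_{\cX/T}$ with $\cO(P)$ by wedging with $dt/t$. Restriction of forms to $X$ then becomes the residue map $\cO(P)\to\cO_S(K_S)$. The sheaf generated by $\cR_N$ is $\cO(NP+Q)$ for some $f$-exceptional divisor $Q$. In particular $k(P+Q/N)$ is $f$-nef. By Theorem~\ref{thm:KV},
\[
H^1\bigl(\cZ,K_{\cZ}+kP+\lceil kQ/N\rceil\bigr)=0.
\]
Hence the restriction map
\begin{equation}\label{eq:restrict}
H^0\bigl(\cZ,(k+1)P+\lceil kQ/N\rceil\bigr)\longrightarrow H^0\bigl(S,(k+1)K_S+\lceil kQ/N\rceil|_S\bigr)
\end{equation}
is surjective. Its source is contained in $\cR_{k+1}$, so its target is contained in $R_{k+1}$.

The forms in $R_N$ generate $\cO_S(NK_S+Q|_S)$. Therefore the coefficient of $F$ in $K_S-h^*K+Q|_S/N$ is $p_N(F)$. It follows that the coefficient of $F$ in
\[
(k+1)(K_S-h^*K)+\lceil kQ/N\rceil|_S
\]
is at least $A(F)-1+k\,p_N(F)$, which exceeds $\ord_F(G)-1$. This coefficient is an integer, so it is at least $\ord_F(G)$. Thus the target of \eqref{eq:restrict} contains $H^0((k+1)K+G)$.
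\end{proof}

\begin{lem}\label{lem:count}
For every $k\ge1$, we have $H^0(kK)\subset R_k$ and
\[
\dim_{\C}R_k/H^0(kK)=\binom k2(n-\mu).
\]
In particular $\mu\le n$, with equality if and only if no curve is polar.
\end{lem}

\begin{proof}
Lemma~\ref{lem:extend} with $k=0$ and $G=0$ gives $H^0(K)\subset R_1$. As $K$ is nef, it is globally generated, and so $p_1(F)\ge0$ for all $F$. Lemma~\ref{lem:extend} with $N=1$ and $G=0$ now gives the inclusion in all degrees.

Let $\overline X$ be the fibre of $\overline{\cX}$ through $0$, let $V$ be its minimal resolution, and let $V'$ be a nearby smooth fibre. The reflexive extension of $\omega_{\overline{\cX}/T}^{\otimes k}$ across $0$ is flat over $T$. Its restriction to $\overline X$ has stalk $R_k$ at $0$. Since $H^1(\tX,kK)=0$, we obtain
\[
\chi(V',kK_{V'})=\chi(V,kK_V)+\dim_{\C}R_k/H^0(kK).
\]
Rationality and flatness give $\chi(\cO_V)=\chi(\cO_{\overline X})=\chi(\cO_{V'})$. By Riemann--Roch, the dimension in question is $\binom k2(K_{V'}^2-K_V^2)$. By Noether's formula,
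\[
K_{V'}^2-K_V^2=e(V)-e(V')=(1+n)-(1+\mu).\qedhere
\]
\end{proof}

\subsection{Growing a divisor of poles}

Lemma~\ref{lem:extend} requires control of $p_N$ on all curves over $X$, whereas being polar is a condition on the curves $E_v$ only. We pass from one to the other by building a nef divisor, adding one polar curve at a time.

\begin{defn}
Let $N\ge1$, and let $G$ be an effective integral divisor supported on $E$. The pair $(N,G)$ is \textit{admissible} if $NK+G$ is nef and $H^0(NK+G)\subset R_N$.
\end{defn}

For example, $(1,0)$ is admissible. If $(N,G)$ is admissible, then $NK+G$ is globally generated, so
\begin{equation}\label{eq:admissible}
\ord_F(G)\le N\,p_N(F)\qquad\text{for every curve $F$ over $X$.}
\end{equation}
In particular, every component of $G$ is polar.

\begin{lem}\label{lem:grow}
There is an admissible pair $(N,G)$ such that the components of $G$ are exactly the polar curves.
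\end{lem}

\begin{proof}
Choose an admissible pair for which $G$ has as many components as possible, and put $L=NK+G$. Let $D$ be the set of polar curves that are not components of $G$.

Suppose that $L\cdot E_v>0$ for some $E_v\in D$. Choose a multiple $N'$ of $N$ with $p_{N'}(E_v)>0$. We claim that
\[
\ord_F(2G+E_v)<A(F)+2N\,p_{N'}(F)
\]
for every curve $F$ over $X$. For $F\ne E_v$, this follows from \eqref{eq:admissible} and Lemma~\ref{lem:blowups}. For $F=E_v$, the left side is $1$ and the right side is greater than $1$. By Lemma~\ref{lem:extend}, all sections of
\[
L'=(2N+1)K+2G+E_v=2L+K+E_v
\]
lie in $R_{2N+1}$. We have $L'\cdot E_v=2L\cdot E_v-2\ge0$. On every other component of $E$, each of $L$, $K$ and $E_v$ has non-negative degree. So $(2N+1,2G+E_v)$ is admissible, contrary to the choice of $G$.

Thus every $E_v\in D$ has $L\cdot E_v=0$. This means that $K\cdot E_v=0$ and that $E_v$ is disjoint from $G$. If $D$ is non-empty, take a form $s\in R_k$ with a pole along a curve of $D$. Write $\dv s=Z-B-B'$, where $Z,B,B'$ are effective and pairwise without common components, $B\ne0$ is supported on $D$, and $B'$ is supported on the components of $G$. Negative definiteness gives
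\[
0=kK\cdot B=Z\cdot B-B^2>0,
\]
which is absurd. Hence $D$ is empty.
\end{proof}

\begin{lem}\label{lem:block}
If every $E_v$ is polar, then $\mu<n$ and $\sum_v(b_v-3)\le1-\mu$.
\end{lem}

\begin{proof}
The first claim is part of Lemma~\ref{lem:count}. Take $(N,G)$ from Lemma~\ref{lem:grow}. Then $G\ge E$, so \eqref{eq:admissible} gives $p_N(F)>0$ for every curve $F$ over $X$. By Lemma~\ref{lem:blowups},
\[
\ord_F(E)\le A(F)<A(F)+p_N(F).
\]
Lemma~\ref{lem:extend} with $k=1$ shows that $H^0(2K+E)\subset R_2$. Since $H^1(\tX,2K)=0$, the quotient $H^0(2K+E)/H^0(2K)$ is $H^0(E,\cO_E(2K+E))$. Lemma~\ref{lem:count} and Riemann--Roch on $E$ now give
\[
n-\mu\ge(2K+E)\cdot E+1=K\cdot E-1=\sum_v(b_v-2)-1.
\]
Subtracting $n$ from both sides proves the lemma.
\end{proof}

\section{Cutting along a non-polar curve}\label{sec:cut}

In this section we fix an admissible pair $(N,G)$, put $L=NK+G$, and fix a non-polar curve $E_v$ with $L\cdot E_v>0$. Let $Y_v$ be the partial resolution obtained by contracting every component of $E$ except $E_v$. We will lift the smoothing to $Y_v$.

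The algebra $\cR=\bigoplus_{k\ge0}\cR_k$ need not be finitely generated \cite{PS26b}, so we cannot use its $\Proj$ as a model of $\cX$. We use only one local ring of the $\Proj$.

\subsection{The local ring along the curve}

Let $\Sigma$ be the multiplicative set of homogeneous elements of $\cR$ whose restriction to $X$ is non-zero and has order $0$ along $E_v$. Define
\[
O=\{a/b\mid a\in\cR_k,\ b\in\Sigma\cap\cR_k,\ k\ge0\}.
\]
This is a subring of the function field $\C(\cX)$, and it contains $\cO_{\cX,0}$.

\begin{lem}\label{lem:quotient}
The ring $O$ is an integrally closed local domain, $\bigcap_jt^jO=0$, and restriction to $X$ identifies $O/tO$ with the discrete valuation ring $\cO_{\tX,E_v}$.
\end{lem}

\begin{proof}
The algebra $\cR$ is the ring of regular functions on the total space of a line bundle over the regular scheme $\cX\setminus0$. So it is an integrally closed domain, and the same is true of the degree zero part $O$ of $\Sigma^{-1}\cR$. The ring $O$ lies in the local ring of $\cX$ at the generic point of $X$. That is a discrete valuation ring with uniformizer $t$, which gives $\bigcap_jt^jO=0$.

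Because $E_v$ is not polar, restriction maps $O$ into $\cO_{\tX,E_v}$. The kernel is $tO$. If $a/b$ restricts to a unit, then $a\in\Sigma$, so $a/b$ is a unit of $O$. Hence $O$ is local.

It remains to prove surjectivity. The globally generated divisor $L$ defines a birational map from $\tX$ onto the normal surface $\Proj\bigoplus_jH^0(jL)$. It does not contract $E_v$, so it is an isomorphism at the generic point of $E_v$. Also, $E_v$ is not a component of $G$. Thus every element of $\cO_{\tX,E_v}$ is a quotient $a/b$, where $a,b\in H^0(jL)$ for some $j$ and the form $b$ has order $0$ along $E_v$. Multiply $a$ and $b$ by a form in $H^0(K)$ of order $0$ along $E_v$. By \eqref{eq:admissible} and Lemma~\ref{lem:extend}, we have $H^0(K+jL)\subset R_{jN+1}$. So both products extend to $\cX$.
\end{proof}

\begin{lem}\label{lem:finite}
The ring $O$ is a regular local ring of dimension $2$, and it is a localization of a finitely generated $\C$-algebra.
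\end{lem}

\begin{proof}
Choose $x\in O$ restricting to a uniformizer of $\cO_{\tX,E_v}$, and $z\in O$ restricting to a coordinate on $E_v\cong\PP^1$. The maximal ideal of $O$ is $\mathfrak n=(t,x)$, and the subfield $\kappa=\C(z)\subset O$ maps isomorphically onto $O/\mathfrak n$. The sequence $t,x$ is regular. So the associated graded ring of $O$ is a polynomial ring in two variables over $\kappa$ by \cite[Thm.~16.2]{Mat86}, which needs no Noetherian hypothesis. Hence the $\mathfrak n$-adic completion of $O$ is $\kappa[[t,x]]$.

The map $O\to\kappa[[t,x]]$ is injective. Indeed, a non-zero element of $O$ has the form $t^ja$ with $a\notin tO$. The image of $a$ in the completion of the discrete valuation ring $O/tO$ is non-zero, and $\kappa[[t,x]]$ is a domain.

In particular $t$ and $x$ are algebraically independent over $\kappa$. Since $\C(\cX)$ is finitely generated of transcendence degree $3$, it is a finite extension of $\kappa(t,x)$. The integral closure of $\kappa[t,x]$ in $\C(\cX)$ is finite over $\kappa[t,x]$ and is contained in $O$. Let $B\subset O$ be its localization at the prime lying under $\mathfrak n$. This is a two-dimensional normal local ring, essentially of finite type over $\C$. By Zariski's theorem on analytic normality, its completion $\widehat B$ is a domain.

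The induced map $\widehat B\to\kappa[[t,x]]$ is a surjection between two-dimensional domains, so it is an isomorphism. Now write an element of $O$ as $a/b$ with $a,b\in B$. Then $a\in b\widehat B\cap B=bB$ by faithful flatness. Therefore $O=B$, and this ring is regular because its completion is.
\end{proof}

\begin{lem}\label{lem:model}
There are a projective morphism $g\colon\cW\to\cX$, with $\cW$ normal and $g$ an isomorphism over $\cX\setminus0$, and an irreducible curve $C\subset g^{-1}(0)$, with the following properties. Near the generic point of $C$, the function $t$ is smooth, the set $g^{-1}(0)$ equals $C$, and $\{t=0\}$ is isomorphic over $X$ to a neighbourhood of the generic point of $E_v$ in $\tX$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:finite}, after passing to a common denominator, $O$ is a localization of $\cO_{\cX,0}[a_1/b,\dots,a_m/b]$ for some $a_i\in\cR_k$ and $b\in\Sigma\cap\cR_k$. Adding more elements, we may assume that the $a_i$ generate $\cR_k$. Then $(b:a_1:\dots:a_m)$ is a morphism $\cX\setminus0\to\PP^m$. Let $\cW$ be the normalization of the closure of its graph in $\cX\times\PP^m$.

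The ring $O$ is the local ring of $\cW$ at a point over $0$ with residue field $\C(z)$. Let $C$ be the closure of this point. The stated properties follow from $O/tO=\cO_{\tX,E_v}$.
\end{proof}

\subsection{Contracting the rest of the fibre}\label{sec:contract}

We now return to analytic germs. The fibre $g^{-1}(0)$ may have many components besides $C$, including surfaces, and we will contract all of them. To see that the new central fibre is normal, we use a variant of Elkik's argument \cite{Elk78}.

\begin{lem}\label{lem:normal}
Let $(\cY,y)$ be a normal threefold germ, and let $t$ be a function vanishing at $y$ such that $Y=\{t=0\}$ is smooth away from $y$. If the normalization of $Y$ has rational singularities, then $Y$ is normal.
\end{lem}

\begin{proof}
Note that $\cY$ is smooth along $Y\setminus y$. Let $\Omega$ be the canonical module of $\cO_{\cY,y}$, and let $\Omega_0$ be the module of germs at $y$ of holomorphic $2$-forms on $Y\setminus y$. The latter is the canonical module of the normalization of $Y$, so it has depth $2$. Taking the residue of $\eta/t$ for $\eta\in\Omega$ gives an injection $\Omega/t\Omega\to\Omega_0$.

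Take a resolution $\cZ\to\cY$ on which the strict transform $S$ of $Y$ is smooth. By Grauert--Riemenschneider vanishing, $H^0(\cZ,K_{\cZ}+S)\to H^0(S,K_S)$ is onto. By Lemma~\ref{lem:rational}(4), its target is $\Omega_0$. Thus $\Omega/t\Omega=\Omega_0$, and $\Omega$ has depth $3$.

Choose a Noether normalization $\Lambda=\C\{x_1,x_2,x_3\}\subset\cO_{\cY,y}$. The module $\Omega\cong\Hom_\Lambda(\cO_{\cY,y},\Lambda)$ is free over $\Lambda$ by the Auslander--Buchsbaum formula. The normal ring $\cO_{\cY,y}$ is a reflexive $\Lambda$-module, so it is free as well. Hence $\cY$ and $Y$ are Cohen--Macaulay. Since $Y$ is smooth away from $y$, it is normal.
\end{proof}

\begin{lem}\label{lem:cut}
The smoothing lifts to $Y_v$.
\end{lem}

\begin{proof}
Take $g\colon\cW\to\cX$ and $C$ from Lemma~\ref{lem:model}. Through a general point $c\in C$, choose a small smooth surface $H$ transverse to $C$ whose closure meets $g^{-1}(0)$ only at $c$. After shrinking $\cX$, the surface $H$ is a closed Cartier divisor in $\cW$, and it is finite over $\cX$.

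We first show that a multiple of $H$ is free of base points, by the argument of Zariski and Fujita \cite{Fuj83}. Since $H$ is finite over $\cX$, there are exact sequences
\[
g_*\cO(jH)\to g_*\cO_H(jH)\to R^1g_*\cO((j-1)H)\to R^1g_*\cO(jH)\to0.
\]
The last two sheaves are coherent and supported at $0$. Their lengths cannot decrease forever, so the first arrow is surjective for large $j$. For such $j$, some section of $\cO(jH)$ is non-zero at $c$. After shrinking $\cX$ again, this section and the one defining $jH$ have no common zero. They define a map $\cW\to\cX\times\PP^1$. Let
\[
\cW\to\cY\to\cX\times\PP^1
\]
be its Stein factorization.

The threefold $\cY$ is normal, and $\cY\to\cX$ is an isomorphism over $\cX\setminus0$. Every component of $g^{-1}(0)$ other than $C$ is disjoint from $H$, so it maps to a point of $\cY$. The curve $C$ is not contracted. Hence the fibre of $\cY$ over $0\in\cX$, being connected, is the image of $C$. By Zariski's main theorem, $\cW\to\cY$ is an isomorphism near a general point of $C$.

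By Lemma~\ref{lem:model}, the central fibre $Y=\{t=0\}\subset\cY$ and the surface $Y_v$ are therefore isomorphic over $X$ outside finite sets. Both are proper over $X$, so $Y_v$ is the normalization of $Y$. Its singularities are rational, and Lemma~\ref{lem:normal} gives $Y=Y_v$. Finally, $\cY$ is flat over $\Delta$ because $t$ is not a zero divisor on it.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:lift}}\label{sec:main}

We first cut a smoothing repeatedly until only blocks and rational double points remain.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We use induction on $n$.

\medskip\noindent\textbf{Case 1: }all $b_v=2$.

Then $X$ is a rational double point, so $\mu=n$ and \eqref{eq:main} reads $-n\le1-n$. We take $Y=X$.

\medskip\noindent\textbf{Case 2: }every $E_v$ is polar.

By Lemma~\ref{lem:block}, we can again take $Y=X$.

\medskip\noindent\textbf{Case 3: }neither of these holds.

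Take $(N,G)$ from Lemma~\ref{lem:grow}. If $G=0$, no curve is polar, and we choose $v$ with $b_v\ge3$. If $G\ne0$, we use the connectedness of $\Gamma$ to choose a non-polar curve $E_v$ that meets $G$. Either way, $E_v$ is non-polar and $(NK+G)\cdot E_v>0$.

By Lemma~\ref{lem:cut}, the smoothing lifts to a family $\cY$ with central fibre $Y_v$. The singular points of $Y_v$ are rational, and their graphs are the components of $\Gamma\setminus v$. Apply the induction hypothesis to the germ of $\cY$ at each of these points. The resulting modifications are isomorphisms away from the points, so they glue to a modification of $\cY$. This is the required lift.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:defect}]
If $\Def(X)$ is irreducible, then $d(X)=0$ by Theorem~\ref{thm:artin}. Conversely, suppose that $d(X)=0$ and that $\Def(X)$ has a second component. Choose an arc in that component which has smooth general fibre and is not contained in the Artin component. Lift this smoothing as in Theorem~\ref{thm:lift}. By \eqref{eq:additive}, all singular points of $Y$ are rational double points. After a finite base change their smoothings can be simultaneously resolved, and this gives a simultaneous resolution of the original family. This contradicts Theorem~\ref{thm:artin}.

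For the formula, lift a smoothing with $n-\mu=d(X)$ as in Theorem~\ref{thm:lift}. The graphs $\Gamma_y$ form a separated collection, and they are light because $\mu_y\ge0$. By \eqref{eq:additive}, we have $d(X)\le\sum_yd(X_{\Gamma_y})$. Lemma~\ref{lem:monotone} gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\mu\le n$ for every smoothing, \ref{it:mu} says that $d(X)=0$. So \ref{it:mu} and \ref{it:irr} are equivalent by Corollary~\ref{cor:defect}. Both graphs in \ref{it:graph} have positive defect by Remark~\ref{rem:T}. Hence \ref{it:mu} implies \ref{it:graph} by Lemma~\ref{lem:monotone}.

Now assume \ref{it:graph}, and lift a smoothing as in Theorem~\ref{thm:lift}. Each $b_v-3$ is either $0$ or at least $2$. So \eqref{eq:main} forces every $\Gamma_y$ to consist of $(-3)$-vertices. No two such vertices are adjacent, so $\Gamma_y$ is a single vertex $v$.

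For $j\ge1$ we have $(2K+jE_v)\cdot E_v=2-3j<0$. Thus no bicanonical form on a punctured neighbourhood of $y$ has a pole along $E_v$. Lemma~\ref{lem:count}, applied at $y$ with $k=2$, gives $\mu_y=n_y$. By \eqref{eq:additive}, we conclude that $\mu=n$.
\end{proof}

\begin{rem}
When all $b_v\ge5$, no subgraph satisfies \eqref{eq:main}, so $Y=\tX$. In the setting of Conjecture~\ref{conj}, every smoothing therefore has a simultaneous resolution without any base change.
\end{rem}

\end{document}
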